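\documentclass[10pt,leqno]{amsart}
\usepackage[textwidth=420pt,hmarginratio=1:1]{geometry}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hd}{\mathcal H_d}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\e}{\mathsf e}
\newcommand{\tO}{\widetilde O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Aut}{\operatorname{Aut}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[The second term of hypersingular Riesz energy]{The Second Term of the Minimal Hypersingular Riesz Energy With an External Field}
\author{Claude}
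\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the second term in the asymptotics of the minimal $N$-point Riesz $s$-energy, $s\ge d$, on a smooth closed $d$-dimensional manifold, for smooth external fields whose limiting density is positive. It has order $N^2$, and its coefficient is the finite part of the divergent energy of the limiting distribution, with an additional local term when $s=d$. The expansion holds for $d\le s<d+4/5$ in every dimension $d\ge2$, and for $d\le s<d+1$ in dimensions $2$, $8$ and $24$. In these three dimensions the range is sharp: the expansion on the sphere, conjectured by Brauchart, Hardin and Saff for all $s<d+2$, is false for $d+1\le s<d+2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $A\subset\R^p$ be a compact set of dimension $d$ and $q$ an external field on $A$. We study the least value $\mathcal E^q_{s,d}(A,N)$, over $N$-point sets $\omega\subset A$, of
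\[
E_s(\omega)+\frac{\tau_{s,d}(N)}{N}\sum_{x\in\omega}q(x),\qquad E_s(\omega):=\sum_{x\ne y\in\omega}|x-y|^{-s},
\]
where $\tau_{s,d}(N)=N^{1+s/d}$ for $s>d$ and $\tau_{d,d}(N)=N^2\log N$. The leading term of this minimum depends only on the local arrangement of the points. Our aim is the next term, in which the global shape of $A$ and of the limiting distribution first appears.

In the integrable range $s<d$, second terms have been obtained by Petrache and Serfaty \cite{PS} for Euclidean space with a confining field, and by B\'etermin and Sandier \cite{BeSa} for the logarithmic energy on $\Sp^2$. For $s\ge d$ they are known on the circle \cite{BrHS09} and on smooth closed curves \cite{Bor}. We know of no determination of the second term when $s\ge d\ge2$, even for $q\equiv0$.

\subsection{Hypersingular Riesz kernels}

The Poppy-seed bagel theorem \cite{HS,BHS} gives the leading term for $q\equiv0$ in terms of a constant $C_{s,d}$; here $C_{d,d}$ is the volume of the unit ball. Hardin, Saff and Vlasiuk extended it to external fields.

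\begin{thm}[{\cite[Theorem 2.1]{HSV}}]\label{A}
Let $s\ge d$ and let $A$ be compact and $d$-rectifiable with $\Hd(A)>0$, and contained in a $d$-dimensional $C^1$ manifold if $s=d$. Let $q$ be lower semi-continuous and finite on a set of positive measure. Put
\[
M:=C_{s,d}(1+s/d),\qquad \rho:=\Big(\frac{L_1-q}{M}\Big)_+^{d/s},\qquad d\mu:=\rho\,d\Hd,
\]
with $L_1$ chosen so that $\mu(A)=1$. Then
\[
\mathcal E^q_{s,d}(A,N)=\big(S(q,A)+o(1)\big)\tau_{s,d}(N),\qquad S(q,A):=\int\big(C_{s,d}\rho^{s/d}+q\big)\,d\mu .
\]
The normalized counting measures of any configurations with these asymptotics converge weak$^*$ to $\mu$.
\end{thm}

The later extension \cite{HSV2} allows weights and more general sets, and is again a first-order statement.

For the sphere, Brauchart, Hardin and Saff \cite[Conjecture 3]{BrHS12} predicted that the next term for $d<s<d+2$ is $V_s(\Sp^d)N^2$, where
\[
V_s(\Sp^d)=2^{d-s-1}\frac{\Gamma((d+1)/2)\,\Gamma((d-s)/2)}{\sqrt\pi\,\Gamma(d-s/2)}
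\]
is the analytic continuation of the continuous energy. We take their conjecture to mean that
\begin{equation}\label{conj}
\mathcal E^0_{s,d}(\Sp^d,N)=\frac{C_{s,d}}{\Hd(\Sp^d)^{s/d}}N^{1+s/d}+V_s(\Sp^d)N^2+o(N^2).
\end{equation}
They also predicted an $N^2$ term for $s=d$, with coefficient $-0.085768\ldots$ on $\Sp^2$ \cite[Conjecture 5]{BrHS12}. Improving on L\'opez-G\'omez \cite{LG}, Steinerberger \cite{St} recently proved the upper bound with this coefficient. The best lower bound recorded in \cite{St}, due to Brauchart, has coefficient $-0.1056\ldots$.

In three dimensions we use the sharpness of the linear programming bound of Cohn and Kumar \cite{CK}. Let $\Lambda_2,\Lambda_8,\Lambda_{24}$ be the hexagonal, $E_8$ and Leech lattices, scaled to covolume one.

\begin{thm}\label{B}
Let $d\in\{2,8,24\}$ and $g(z)=e^{-\alpha|z|^2}$, $\alpha>0$. There is a real radial Schwartz function $F$ on $\R^d$ with
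\[
F\le g,\qquad \widehat F\ge0,\qquad \widehat F(0)-F(0)=\sum_{v\in\Lambda_d\setminus\{0\}}g(v).
\]
\end{thm}

For $d=8,24$ this is due to Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}. For $d=2$ it is Lemma 6.2 of the recent preprint \cite{OAI}, on which our statements specific to $d=2$ therefore depend. No other property of $F$ is used.

Several ingredients have earlier sources. Averaging over tilings for a lower bound goes back to Graf and Schenker \cite{GS}. Filling the tiles independently for an upper bound follows Lewin, Lieb and Seiringer \cite{LLS}. We apply Theorem \ref{B} against a background measure, as in \cite{CdCI}, and we use sums of localized waves of the kind found in \cite{Don}. That curvature forces defects into a spherical crystal is the physical picture of Bowick, Nelson and Travesset \cite{BNT}.

Section \ref{s_main} states the results, Section \ref{s_ex} evaluates them on $\Sp^2$, and Section \ref{s_proofs} contains the proofs.

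\subsection{Notation}
We write $\sigma:=s-d$, $h:=N^{-1/d}$, $\tau:=\tau_{s,d}(N)$, and $\beta_d:=dC_{d,d}$ for the area of $\Sp^{d-1}$. Put
\[
I_\sigma(\epsilon):=\beta_d\,\epsilon^{-\sigma}/\sigma\quad(\sigma>0),\qquad I_0(\epsilon):=\beta_d\log(1/\epsilon).
\]
For a lattice $\Lambda$, $\zeta_\Lambda(s):=\sum_{v\in\Lambda\setminus\{0\}}|v|^{-s}$. The counting measure of $\omega$ is $\nu$, and $\hat v:=v/|v|$. Constants $c,C>0$ do not depend on $N$, and $\tO(\cdot)$ denotes a bound up to a fixed power of $\log N$.

\section{Main results}\label{s_main}

\subsection{A two-term Poppy-seed theorem}
For a smooth density $\rho$ on a smooth closed manifold and $0\le\sigma<1$, the Hadamard finite part
\[
V_s(\mu):=\lim_{\epsilon\to0}\Big(\iint_{|x-y|>\epsilon}\frac{d\mu(x)\,d\mu(y)}{|x-y|^s}-I_\sigma(\epsilon)\int\rho^2\,d\Hd\Big)
\]
exists (compare \cite{OHS}). For the uniform measure on a sphere it exists for $\sigma<2$, and on $\Sp^d$ it equals $V_s(\Sp^d)$ when $0<\sigma<2$.

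\begin{theorem}\label{main}
Let $d\ge2$, let $A\subset\R^p$ be a compact $d$-dimensional $C^\infty$ submanifold without boundary, and let $q\in C^\infty(A)$ satisfy $\max q<L_1$. Assume that either
\begin{enumerate}
\item[(a)] $d\le s<d+4/5$, or
\item[(b)] $d\in\{2,8,24\}$ and $d\le s<d+1$.
\end{enumerate}
Then, for $s>d$,
\[
\mathcal E^q_{s,d}(A,N)=S(q,A)N^{1+s/d}+V_s(\mu)N^2+o(N^2),
\]
and, for $s=d$,
\[
\mathcal E^q_{d,d}(A,N)=S(q,A)N^2\log N+\Big(V_d(\mu)+\int\rho^2\big(\xi_d+C_{d,d}\log\rho\big)d\Hd\Big)N^2+o(N^2),
\]
where $\xi_d$ depends only on $d$. For $d\in\{2,8,24\}$,
\begin{equation}\label{consts}
C_{s,d}=\zeta_{\Lambda_d}(s)\quad(s>d),\qquad \xi_d=\lim_{s\to d}\Big(\zeta_{\Lambda_d}(s)-\frac{\beta_d}{s-d}\Big).
\end{equation}
\end{theorem}

The first identity in \eqref{consts} is a known consequence of Theorem \ref{B}. The expansion in case (a) does not use Theorem \ref{B}. The condition $\max q<L_1$ means that $\rho>0$. It holds for $q\equiv0$, and for the fields $q=-M\rho^{s/d}$ used in \cite{HSV} to generate a prescribed smooth positive density $\rho$.

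\subsection{Sharpness of the range}

\begin{theorem}\label{sharp}
Let $d\in\{2,8,24\}$ and $d<s<d+2$. There is $c>0$ such that, for all large $N$,
\[
\mathcal E^0_{s,d}(\Sp^d,N)\ge\frac{C_{s,d}}{\Hd(\Sp^d)^{s/d}}N^{1+s/d}+V_s(\Sp^d)N^2+cN^{1+(s-1)/d}.
\]
\end{theorem}

The last exponent is at least $2$ exactly when $s\ge d+1$. The two theorems therefore decide \eqref{conj} in these dimensions.

\begin{corollary}
Let $d\in\{2,8,24\}$ and $d<s<d+2$. Then \eqref{conj} holds if and only if $s<d+1$.
\end{corollary}

\begin{remark}
In the other dimensions we prove \eqref{conj} only for $s<d+4/5$. Also, Theorem \ref{main} assumes more than Theorem \ref{A}: it does not cover rough sets or densities that vanish somewhere.
\end{remark}

\section{Examples}\label{s_ex}

\begin{example}
Let $A=\Sp^2$, $s=2$ and $q\equiv0$. Then $\rho=1/(4\pi)$ and $V_2(\mu)=\frac12\log2$, so
\[
\mathcal E^0_{2,2}(\Sp^2,N)=\tfrac14N^2\log N+\Big(\frac{\xi_2}{4\pi}-\frac{\log\pi}{4}\Big)N^2+o(N^2).
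\]
By Kronecker's limit formula the coefficient of $N^2$ is $-0.085768\ldots$. This is the value conjectured in \cite{BrHS12}, so the upper bound of \cite{St} is sharp.
\end{example}

\begin{example}
On $\Sp^2$ let $2<s<3$, $|a|<1$, $\rho=(1+ax_3)/(4\pi)$ and $q=-M\rho^{s/2}$. The Funk--Hecke formula, continued analytically in $s$, gives the coefficient of $N^2$ as
\[
V_s(\mu)=\frac{2^{1-s}}{2-s}\Big(1+\frac{a^2s}{3(4-s)}\Big).
\]
\end{example}

\section{Proofs}\label{s_proofs}

Until Section \ref{s_sharp} we assume $0\le\sigma<1$.

\subsection{Auxiliary lemmas}

We use the isotropic Poisson hyperplane tessellation \emph{of scale $L$} of a Euclidean space. Two points at distance $r$ lie in the same cell with probability $e^{-r/L}$, and a ball of radius $r$ is met by a hyperplane with probability at most $Cr/L$. Outside an event of probability $Ce^{-c\ell/L}$, all cells meeting a given ball of radius $L$ have diameter at most $\ell$. Indeed, it suffices that the process contain a member of each of finitely many sets of hyperplanes, each of intensity at least $c\ell/L$.

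For a radial kernel $\kappa$ put $f[\kappa]:=\lim_{\epsilon\to0}\big(\int_{|z|>\epsilon}\kappa\,dz-I_\sigma(\epsilon)\big)$, the integral being over $\R^d$. Let $\kappa_L(r):=r^{-s}e^{-r/L}$ and $f_L:=f[\kappa_L]$. Thus $f_L=\beta_d\Gamma(-\sigma)L^{-\sigma}$ if $\sigma>0$, and $f_L=\beta_d(\log L+\Gamma'(1))$ if $\sigma=0$. We also need
\[
J(r):=\frac1{\Gamma(s-1)}\int_0^1a^{s-2}e^{-ar}\,da .
\]
The difference $r^{1-s}-J(r)$ is positive, decreasing and integrable over $\R^d$.

A stationary point process $X$ in $\R^d$ has the pair measure
\[
\gamma(U):=\Ex\sum_{x\in X\cap[0,1]^d}\#\{y\in X\setminus\{x\}:y-x\in U\}.
\]
Let $e_L(m)$ be the infimum of $\int\kappa_L\,d\gamma$ over stationary processes of intensity $m$.

\begin{lemma}\label{flat}
There is a constant $\xi$ such that
\[
0\le e_L(m)-\e(m)-m^2f_L\le Cm^{1+(s-1)/d}/L,
\]
where $\e(m):=\xi m^{1+s/d}$ if $\sigma>0$ and $\e(m):=m^2(\xi+C_{d,d}\log m)$ if $\sigma=0$. If $\sigma>0$, then $\xi=C_{s,d}$. If $\xi_d$ denotes the value for $\sigma=0$, then \eqref{consts} holds for $d\in\{2,8,24\}$.
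\end{lemma}

\begin{proof}
By scaling, take $m=1$. Let $L<L'$ and $1/L''=1/L-1/L'$. Fill the cells of a tessellation of scale $L''$ with independent copies of $X$. The new process has pair measure $e^{-r/L''}\gamma+(1-e^{-r/L''})dz$. Hence
\[
e_{L'}(1)-f_{L'}\le e_L(1)-f_L.
\]

If $F$ is continuous, integrable and positive definite, $F\le g$ and $g\ge0$, then
\begin{equation}\label{LPstat}
\int g\,d\gamma\ge\int F\,dz-F(0).
\end{equation}
To see this, restrict $X$ to a large cube and apply Jensen's inequality to the convex form $\iint F$. Take $g=\kappa_{L'}-\kappa_L$ and $F=J(r)\int_{1/L'}^{1/L}e^{-ar}da$. This $F$ is a positive mixture of functions $e^{-ar}$, so it is positive definite in every dimension. Since $F(0)+\int(g-F)\le C/L$, we get
\[
e_{L'}(1)-f_{L'}\ge e_L(1)-f_L-C/L.
\]
The first claim follows with $\xi:=\lim_{L\to\infty}(e_L(1)-f_L)$.

Let $\sigma>0$, so that $f_L\to0$. The refilling argument with $L'=\infty$ gives processes with $\int r^{-s}d\gamma$ arbitrarily close to $\xi$. Restrict them to large cubes and use Theorem \ref{A} for a cube, with Jensen's inequality. This gives $C_{s,d}\le\xi$. Conversely, repeat a minimizer of a large cube periodically, with relatively small gaps, and translate it at random. This gives $e_L(1)\le C_{s,d}$, hence $\xi\le C_{s,d}$.

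Finally, $\kappa_L$ is a positive mixture of Gaussians. For $d\in\{2,8,24\}$, Theorem \ref{B} and \eqref{LPstat} therefore give $e_L(1)=\sum_{v\in\Lambda_d\setminus\{0\}}\kappa_L(|v|)$. Let $L\to\infty$. When $\sigma=0$, partial summation shows that $\xi$ and the limit in \eqref{consts} both equal $\lim_{R\to\infty}\big(\sum_{0<|v|\le R}|v|^{-d}-\beta_d\log R\big)$.
\end{proof}

We next make the limiting density uniform. Multiply the metric of $A$ by $\rho^{2/d}$, so that its volume becomes $\mu$, and embed the result isometrically in some $\R^{p'}$ \cite{Nash}. Write $\|x-y\|$ for the distance in $\R^{p'}$; in sums over pairs, $r$ means $\|x-y\|$. All Riemannian notions refer to the new metric. Put
\[
w:=\rho^{s/d},\qquad u:=\sqrt w,\qquad \bar w:=\int w\,d\mu.
\]
Since $\|x-y\|=\rho(x)^{1/d}|x-y|(1+O(|x-y|))$,
\[
|x-y|^{-s}=u(x)u(y)r^{-s}+K(x,y),\qquad |K(x,y)|\le Cr^{1-s},
\]
with $K$ continuous off the diagonal. For small $r$, the image of $u\,d\mu$ under $y\mapsto\|x-y\|$ has density $\beta_dr^{d-1}(u(x)+O(r))$. Hence
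\[
W(x):=\lim_{\epsilon\to0}\Big(\int_{r>\epsilon}u(y)r^{-s}d\mu(y)-u(x)I_\sigma(\epsilon)\Big)
\]
exists uniformly and is continuous. Let $\widetilde V:=\int uW\,d\mu+\iint K\,d\mu\,d\mu$. Replacing the cutoff $r>\epsilon$ by $|x-y|>\epsilon\rho(x)^{-1/d}$ costs $O(\epsilon^{1-\sigma})$. So $\widetilde V=V_s(\mu)$ if $\sigma>0$, and $\widetilde V=V_d(\mu)+C_{d,d}\int\rho^2\log\rho\,d\Hd$ if $\sigma=0$.

For finite $\omega\subset A$ of \emph{any} cardinality define
\[
n:=\frac1{N\bar w}\sum_{x\in\omega}w(x),\qquad G_N(\omega):=E_s(\omega)-M\tau\bar w\,n+L_1\tau .
\]
Since $q=L_1-Mw$, this is the energy with external field when $\#\omega=N$. Theorem \ref{main} asserts that $\mathcal E^q_{s,d}(A,N)=T_N+o(N^2)$, where
\[
T_N:=\bar w\big(\e(N)-M\tau\big)+L_1\tau+\widetilde VN^2 .
\]

Call a sequence of configurations \emph{separated} if its mutual distances are at least $c(\tau/N)^{-1/s}$. For $\sigma>0$ this bound is $ch$. Call the sequence \emph{regular} if moreover $E_s=O(\tau)$ and $\nu/N\to\mu$ weak$^*$.

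\begin{lemma}\label{reg}
\begin{enumerate}
\item[(i)] Removing a point, or adding a suitable point when $\#\omega\le2N$, raises $G_N$ by at most $C\tau/N$.
\item[(ii)] Any configuration can be made separated by deletions that lower $G_N$ by at least $\tau/N$ per deleted point.
\item[(iii)] A separated sequence with $G_N\le S(q,A)\tau+o(\tau)$ is regular.
\item[(iv)] A regular sequence satisfies $\sum_{0<r\le\epsilon}r^{1-s}\le C\epsilon^{1-\sigma}N^2+o(N^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Removal is clear. To add a point, average the potential of $\omega$ over the points of $A$ at distance at least $ch$ from $\omega$.

(ii) Delete every point that has a neighbor within $c(\tau/N)^{-1/s}$, with $c$ small.

(iii) Since $E_s(\omega)\ge c\,\tau_{s,d}(\#\omega)$, we have $\#\omega=O(N)$ and $E_s=O(\tau)$. Pass to a subsequence with $\#\omega/N\to a$. Then $a>0$, because $S(q,A)<L_1$. Theorem \ref{A} for the field $a^{-s/d}(q-L_1)$ gives
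\[
\liminf G_N/\tau\ge L_1+\min\int\big(C_{s,d}\varrho^{1+s/d}+(q-L_1)\varrho\big)d\Hd ,
\]
the minimum being over densities $\varrho\ge0$ of mass $a$. Without the mass constraint, the right side equals $S(q,A)$ and $\rho$ is the only minimizer. Thus $a=1$, and Theorem \ref{A} gives $\nu/N\to\mu$.

(iv) For $\sigma>0$ use separation. For $\sigma=0$ let $P(t)$ count the pairs with $r\le t$, the diagonal included. Partitioning $A$ into sets of diameter at most $t'\le t$ and using Cauchy--Schwarz gives $P(t)\le C(t/t')^dP(t')$. So for $t\ge\sqrt h$,
\[
C\tau\ge\int_h^{\sqrt h}(P(t')-\#\omega)\,t'^{-d-1}dt'\ge cP(t)t^{-d}\log N-CN^2 ,
\]
that is, $P(t)\le CN^2t^d$. The pairs with $r\le\sqrt h$ contribute $O(\sqrt h\,\tau)$.
\end{proof}

\begin{lemma}\label{split}
Let $r^{-s}=\kappa+k$ with $\kappa,k\ge0$ depending on $N$. Suppose that $\kappa$ is decreasing, $k$ is locally integrable in $\R^d$, and $\int_{\R^d}\min(|z|,1)\kappa\,dz\to0$. Put $f=f[\kappa]$. Then, uniformly in $x$,
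\begin{equation}\label{tail}
\int k(r)u(y)\,d\mu(y)=W(x)-fu(x)+o(1).
\end{equation}
If $k$ is bounded and continuous, every regular sequence satisfies, with $\eta:=\nu-N\mu$,
\begin{equation}\label{R}
\begin{aligned}
E_s(\omega)={}&\sum_{x\ne y}u(x)u(y)\kappa(r)+\iint u(x)u(y)k(r)\,d\eta\,d\eta\\
&-\bar w\big[fN^2(2n-1)+k(0)Nn\big]+\widetilde VN^2+o(N^2).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The density of distances given above shows that the finite part of $\int\kappa u\,d\mu$ is $fu(x)+o(1)$. This is \eqref{tail}. For \eqref{R}, expand $\nu=N\mu+\eta$ in $\iint uuk\,d\nu\,d\nu$, remove the diagonal, and use \eqref{tail} and $N^{-1}\int uW\,d\nu\to\int uW\,d\mu$. Lemma \ref{reg}(iv) gives $N^{-2}\sum_{x\ne y}K\to\iint K\,d\mu\,d\mu$.
\end{proof}

The next lemma frees the constructions from having exactly $N$ points.

\begin{lemma}\label{count}
Suppose that
\begin{equation}\label{LB}
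\inf_\omega G_N(\omega)\ge T_N-o(N^2).
\end{equation}
Suppose also that $G_N\le T_N+o(N^2)$ holds for configurations $\omega^\pm$ with $\#\omega^-\le N\le\#\omega^+$ if $\sigma>0$, or for a configuration with $N+o(N/\log N)$ points if $\sigma=0$. Then $\mathcal E^q_{s,d}(A,N)=T_N+o(N^2)$.
\end{lemma}

\begin{proof}
By Lemma \ref{reg}(i), adding or removing $o(N^3/\tau)$ points costs $o(N^2)$. This settles $\sigma=0$.

Let $\sigma>0$, so that $N^3/\tau=Nh^\sigma$. By Lemma \ref{reg} and \eqref{LB}, deleting $o(Nh^\sigma)$ points makes $\omega^\pm$ regular. Cover $A$ by finitely many small geodesic balls and let them grow one after another. We get sets $A_t$ increasing from $\emptyset$ to $A$. For $a\ge h$, the $a$-neighborhood of $\partial A_t$ contains at most $CNa$ points of $\omega^\pm$. Put
\[
\omega'=(\omega^+\cap A_t)\cup(\omega^-\setminus A_t),\qquad \omega''=(\omega^-\cap A_t)\cup(\omega^+\setminus A_t).
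\]
As $t$ grows, $\#\omega'$ moves from $\#\omega^-$ to $\#\omega^+$ by jumps $O(Nh)=o(Nh^\sigma)$. Choose $t$ with $\#\omega'=N+o(Nh^\sigma)$, and delete from $\omega^\pm$ the $O(Nh)$ points within $h$ of $\partial A_t$. With $\eta=\nu^+-\nu^-$,
\[
G_N(\omega')+G_N(\omega'')=G_N(\omega^+)+G_N(\omega^-)-2\int_{A_t}\int_{A\setminus A_t}|x-y|^{-s}d\eta\,d\eta .
\]
At most $CN^2a^{d+1}$ pairs across $\partial A_t$ have $r\le a$, and none has $r<h$. So the pairs with $r\le\epsilon$ contribute $O(N^2\epsilon^{1-\sigma})$. The others contribute $o(N^2)$, uniformly in $t$, by weak$^*$ convergence. Applying \eqref{LB} to $\omega''$ gives $G_N(\omega')\le T_N+o(N^2)$.
\end{proof}

By Lemma \ref{reg}, it suffices to verify \eqref{LB} on regular sequences. For these $n\to1$.

\subsection{Proof of Theorem \ref{main}, case (a)}

Put $L=h^{1/5}$ and $\ell=L\log^2N$. Since $\sigma<4/5$,
\begin{equation}\label{small}
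\tO\big(\tau h/L+\tau\ell^4+N^2\ell^{1-\sigma}+N^2\ell L^{-\sigma}\big)=o(N^2).
\end{equation}

\begin{lemma}\label{local}
For a regular sequence,
\[
\sum_{x\ne y}u(x)u(y)\kappa_{L/2}(r)\ge\bar w\big[\e(Nn)+f_{L/2}N^2n^2\big]-o(N^2).
\]
\end{lemma}

\begin{proof}
We assemble a stationary process in $\R^d$ from random patches of $\omega$.

\textbf{(\textit{i}).} Let $c_0$ be the cell of the origin in the tessellation of $\R^d$ of scale $L$, and let $z_0$ be its centroid. Put
\[
\chi(z,v):=|B(0,\ell)|^{-1}\,\Pb\big(|z+z_0|\le\ell,\ v\in c_0,\ \operatorname{diam}c_0\le\ell\big).
\]
This function vanishes unless $|z|\le2\ell$ and $|v|\le\ell$. It is invariant under simultaneous orthogonal maps of $z$ and $v$, and is $C\ell^{-d}/L$-Lipschitz in $v$. Moreover $\int\chi(z,v)\,dz=e^{-|v|/L}+O(h^{10})$. With $\chi_0:=\chi(\cdot,0)$ we therefore have
\begin{equation}\label{chi}
\chi(z,v)=e^{-|v|/L}\chi_0(z)+\chi_1(z,v),\qquad |\chi_1|\le C\ell^{-d}|v|/L,\qquad \int\chi_1\,dz=O(h^{10}).
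\end{equation}
Let $\vartheta:=\int z_1^2\chi_0\,dz=O(\ell^2)$.

\textbf{(\textit{ii}).} For $a\in A$ use the chart
\[
\pi_a(x):=\big(I+\tfrac\vartheta6\Ric_a\big)^{-1}\exp_a^{-1}x,
\]
and let $w'=w+\vartheta w_1$, with $w_1$ smooth and chosen below. Fix $x$, identify $T_aA$ with $T_xA$ by parallel transport, and use $z=\pi_a(x)$ as a coordinate for $a$. Write
\[
w'(a)\,d\mu(a)=\Omega(x,z)\,dz,\qquad |D\pi_a(x)v|^2=|v|^2+Q_z(v).
\]
Expand in $(z,\vartheta)$ up to $O(\ell^4)$. Terms odd in $z$ vanish on integration against $\chi_0$. Thus $\int\Omega\chi_0=w+\vartheta(w_1+w_2)+O(\ell^4)$, where $w_2$ is smooth and independent of $w_1$ and $N$. Take $w_1=-w_2$.

The expansion of the metric in normal coordinates shows that the even part of $Q_z(v)$ is $\frac13\mathrm{Rm}(v,z,z,v)-\frac\vartheta3\Ric(v,v)+O(\ell^4)$ for $|v|=1$. Here $\mathrm{Rm}$ is the curvature tensor, with trace $\Ric$. Hence
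\begin{equation}\label{bal}
\int\Omega\chi_0\,dz=w(x)+O(\ell^4),\qquad \int\Omega\,Q_z(\hat v)\chi_0\,dz=O(\ell^4).
\end{equation}
The even part of the Jacobian of $\pi_a^{-1}$ is $1+\frac\vartheta6\operatorname{tr}\Ric-\frac16\Ric(z,z)+O(\ell^4)$, whose $\chi_0$-integral is $1+O(\ell^4)$. Integrating the first formula of \eqref{bal} over $x$ therefore gives $\bar w':=\int w'd\mu=\bar w+O(\ell^4)$.

\textbf{(\textit{iii}).} Choose $a$ with law $w'\mu/\bar w'$. Let $Y\subset\R^d$ be the image of $\omega\cap B(a,4\ell)$ under $\pi_a$ followed by a uniformly random isometry $T_aA\to\R^d$. Since $\Omega=w(x)+O(\ell)$, the intensity of $Y$ on $B(0,2\ell)$ is at most $\bar m:=Nn(1+C\ell)$.

In each cell of diameter at most $\ell$, place an independent copy of $Y$. Translate it so that an independent uniform point of $B(0,\ell)$ goes to the centroid, and keep the points inside the cell. Leave the larger cells empty. The resulting process is stationary, with intensity
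\[
m=\frac1{\bar w'}\sum_{x\in\omega}\int\Omega\chi_0\,dz=Nn(1+O(\ell^4)).
\]
Pairs in different cells contribute at most $\bar m^2\int\kappa_L(1-e^{-|z|/L})\,dz=\bar m^2(f_L-f_{L/2})$ to $\int\kappa_L\,d\gamma$. Pairs in the same cell contribute
\[
\frac1{\bar w'}\sum_{x\ne y}\int\Omega(x,z)\chi(z,v_z)\kappa_L(|v_z|)\,dz,\qquad v_z:=\pi_a(y)-\pi_a(x).
\]
Only pairs with $r\le C\ell$ occur. With $v=\exp_x^{-1}y$ we have $v_z=v+O(r\ell^2)$ and $|v_z|^2=r^2(1+Q_z(\hat v)+O(r\ell))$. Therefore
\[
\kappa_L(|v_z|)=\kappa_L(r)\big(1-\tfrac s2Q_z(\hat v)+O(\ell^4+r)\big),\qquad \chi(z,v_z)=\chi(z,v)+O(\ell^{-d}r).
\]
Insert \eqref{chi}. The term with $\chi_0$ is evaluated by \eqref{bal}. The term with $\chi_1$ is $\kappa_L(r)\,O(h^{10}+\ell r/L)$, because $\Omega\cdot(1-\frac s2Q_z)=w(x)+O(\ell)$. So the integral equals
\[
u(x)u(y)\kappa_{L/2}(r)+r^{-s}\,\tO(\ell^4+r).
\]
By separation and \eqref{small}, these errors sum to $o(N^2)$. Lemma \ref{flat} now gives
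\[
\e(m)+m^2f_L\le\frac1{\bar w}\sum_{x\ne y}u(x)u(y)\kappa_{L/2}(r)+\bar m^2(f_L-f_{L/2})+o(N^2).
\]
Since $f_L-f_{L/2}=O(L^{-\sigma})$, \eqref{small} allows us to replace both $m$ and $\bar m$ by $Nn$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Apply \eqref{R} with $k(r)=r^{-1}(1-e^{-2r/L})h^{1-s}J(r/h)$. This kernel is positive definite in $\R^{p'}$, and $\kappa\ge\kappa_{L/2}$. Both $N^2(f-f_{L/2})$ and $Nk(0)$ are $O(\tau h/L)$. Lemma \ref{local} gives
\[
G_N-T_N\ge\bar w\big[\e(Nn)-\e(N)-M\tau(n-1)+f_{L/2}N^2(n-1)^2\big]-o(N^2).
\]
If $\sigma>0$, the bracket is nonnegative for large $N$, by strict convexity of $\e$ and $N^2f_{L/2}=o(\tau)$. If $\sigma=0$, then $f_{L/2}=-\frac15C_{d,d}\log N+O(1)$, and the bracket equals $\frac45C_{d,d}\tau(n-1)^2+o(N^2)$. This proves \eqref{LB}.
\end{proof}

\begin{proof}[Proof of the upper bound]
\textbf{(\textit{i}).} Let $m_0=N(1+\tO(\ell^2))$ and put $\Phi(m):=\e(m)+m^2f_L$. By Lemma \ref{flat} there is a process of intensity $m_0$ with $\int\kappa_Ld\gamma\le\Phi(m_0)+C\tau h/L$. Delete all points with a neighbor within $c(\tau/N)^{-1/s}$.

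On $[0,2N]$ we have $|\Phi'|\le C\tau/N$. For small $c$, each deletion lowers the energy by at least twice this bound. The lower bound in Lemma \ref{flat} then forces the new intensity to be $m=m_0(1-O(h/L))$. After a random rotation we have an isotropic separated process $X$ with
\[
\int\kappa_L\,d\gamma\le\Phi(m)+o(N^2),\qquad \gamma(B(0,a))=\tO(N^2a^d).
\]

\textbf{(\textit{ii}).} Take the tessellation of $\R^{p'}$ of scale $L$, conditioned on all cells that meet $A$ having diameter at most $\ell$. The conditioning changes probabilities by $O(h^{10})$ and at most doubles them.

For each such cell, take normal coordinates at a point of $A$ in the cell, and replace the first coordinate by the integral of the volume density along it. This gives a measure-preserving chart in which the metric is $I+O(\ell^2)$, with derivatives $O(\ell)$, on a ball of radius $4\ell$. Transplant an independent copy of $X$ by this chart and keep the points in the cell. Let $\omega$ be the union. Given the tessellation, its intensity is $m\mu$.

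By \eqref{tail}, pairs in different cells have expected energy
\[
m^2\iint|x-y|^{-s}(1-e^{-r/L})\,d\mu\,d\mu+o(N^2)=m^2(\widetilde V-f_L\bar w)+o(N^2).
\]

Consider pairs in the same cell. By isotropy of $\gamma$ and polar decomposition of the differential of the chart, their expected energy is
\[
\Ex\int d\mu(x)\int_{|v|\le2\ell}|x-y|^{-s}\mathbf 1_{x\sim y}\,d\gamma(v),\qquad y=\exp_x\big(v+Pv+O(\ell|v|^2)\big).
\]
Here $x\sim y$ means that $x$ and $y$ lie in one cell, and the symmetric matrix $P=O(\ell^2)$ depends on $x$ and the cell. Since $\det(I+P)=1$, we have $\operatorname{tr}P=O(\ell^4)$. Also
\[
|x-y|^{-s}=w(x)|v|^{-s}\big(1-s\langle P\hat v,\hat v\rangle+O(\ell^4+|v|)\big).
\]
The point $y$ lies within $C\ell^2|v|$ of the non-random point $\exp_xv$. Hence
\[
\Pb(x\sim y)=e^{-|v|/L}+O(|v|+h^{10}),\qquad \Pb(x\not\sim y)\le C|v|/L.
\]
By the second bound, dropping the indicator in the term with $P$ costs a relative error $O(|v|)$. The spherical mean of $\langle P\hat v,\hat v\rangle$ is $O(\ell^4)$. By \eqref{small}, these pairs contribute at most $\bar w\int\kappa_Ld\gamma+o(N^2)$.

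The terms with $f_L$ cancel, and $\Ex\,n=m/N$. Thus
\[
\Ex\,G_N(\omega)-T_N\le\bar w\big[\e(m)-\e(N)-M\tau(m/N-1)\big]+o(N^2)=o(N^2),
\]
because $\tau(m/N-1)^2=\tO(\tau\ell^4)$. By \eqref{LB} and Markov's inequality, $G_N(\omega)\le T_N+o(N^2)$ with probability tending to one.

\textbf{(\textit{iii}).} As $d\ge2$, each cell holds at most $n_0:=N\ell^2\log^CN$ points. Given the tessellation, $\#\omega-m$ is a sum of independent centered variables bounded by $n_0$. Its variance $\mathsf v$ is at most $n_0m$. For $\sigma=0$, take $m_0=N$ and use Chebyshev's inequality.

For $\sigma>0$, we claim that each of the events $\#\omega\ge m-2n_0$ and $\#\omega\le m+2n_0$ has probability at least $1/16$. If $\mathsf v\le n_0^2$, use Chebyshev's inequality. Otherwise the fourth moment is at most $4\mathsf v^2$. H\"older's inequality then gives $\Ex(\#\omega-m)_\pm\ge\sqrt{\mathsf v}/4$, and Cauchy--Schwarz proves the claim. The choices $m_0=N\pm4n_0$ yield $\omega^\pm$, and Lemma \ref{count} applies.
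\end{proof}

\subsection{Proof of Theorem \ref{main}, case (b)}

We may assume $\sigma>0$. Write $\Lambda=\Lambda_d$ and $\lambda=h^{-\epsilon}$. Exponents in expressions $\lambda^C$ will not depend on $\epsilon$, which is fixed at the end so small that $\lambda^Ch=o(h^\sigma)$. A quantity is \emph{negligible} if it is $O(h^j)$ for every $j$.

With $g_t(r)=e^{-r^2/t^2}$, split $r^{-s}=\kappa+k$ as
\[
\kappa=\frac2{\Gamma(s/2)}\int_0^{\lambda h}g_t\,t^{-s-1}dt,\qquad k=\frac2{\Gamma(s/2)}\int_{\lambda h}^\infty g_t\,t^{-s-1}dt .
\]
Then $k$ is positive definite, $f=-\int_{\R^d}k$, and $|\nabla^jk|\le C_j(\lambda h)^{-j}(\lambda h+r)^{-s}$. For a lattice $\Lambda'$ near $\Lambda$, of density $n'$, Poisson summation for $k$ gives
\begin{equation}\label{ewald}
\sum_{v\in\Lambda'\setminus\{0\}}\kappa(h|v|)=h^{-s}\zeta_{\Lambda'}(s)+fNn'+k(0)
\end{equation}
up to an error that is negligible together with its derivative under dilations. Put
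\[
\Theta_t(n):=Nn\sum_{v\in\Lambda\setminus\{0\}}g_t(hn^{-1/d}|v|).
\]

\begin{lemma}\label{LP}
Let $\omega$ be $ch$-separated with $n\ge1/2$, and let $h/\lambda\le t\le\lambda h$. Then
\[
\sum_{x\ne y}u(x)u(y)g_t(r)\ge\bar w\big[\Theta_t(1)+(n-1)\Theta_t'(1)\big]-CN\lambda^Ch .
\]
If $A$ is a round sphere of unit measure, $u\equiv1$ and $\|\cdot\|=|\cdot|$, the last factor $h$ can be replaced by $h^{4/3}$.
\end{lemma}

\begin{proof}
Rescale Theorem \ref{B} to get $F\le g_t$ with $\widehat F\ge0$ and $N^2\widehat F(0)-NF(0)=\Theta_t(1)$. Then $0\le F(0)\le1$, and $\int F\ge0$ gives $\|F\|_1\le2\|g_t\|_1\le Ct^d$. By Poisson summation, $N^2n^2\widehat F(0)-NnF(0)\le\Theta_t(n)$ for all $n>0$, with equality at $n=1$. The two sides therefore have the same tangent there:
\begin{equation}\label{tangent}
N^2(2n-1)\widehat F(0)-NnF(0)=\Theta_t(1)+(n-1)\Theta_t'(1).
\end{equation}

Let $\chi\ge0$ be a smooth radial bump of radius $\ell$, to be chosen, with $\int\chi^2=1$. Then $0\le1-\chi*\chi\le C|z|^2/\ell^2$. Since $F\le g_t$,
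\[
I:=\int\chi\,(F*\chi)=\widehat F(0)-\int F(1-\chi*\chi)\ge\widehat F(0)-Ct^{d+2}/\ell^2 .
\]
For finite $Y\subset\R^d$, apply positive definiteness of $F$ to the measure $\chi\cdot(\sum_{y\in Y}\delta_y-N\,dz)$. This gives
\[
\sum_{y\ne y'}\chi(y)\chi(y')g_t(|y-y'|)\ge2N\sum_y\chi(y)(F*\chi)(y)-N^2I-F(0)\sum_y\chi(y)^2 .
\]
Take $Y=\pi_a(\omega\cap B(a,2\ell))$ with $\pi_a=\exp_a^{-1}$, and integrate against $w(a)\,d\mu(a)$. We use the notation $\Omega$, $Q_z$, $v_z$ of Lemma \ref{local}, with $\vartheta=0$.

For even $\varphi$ supported in $B(0,\ell)$ we have $\int\Omega\varphi=w(x)\int\varphi+O(\ell^2\|\varphi\|_1)$. Also $\|\chi(F*\chi)\|_1\le Ct^d$. So the right side becomes at least $\bar w$ times \eqref{tangent}, minus $CN\lambda^C(\ell^2+h^2/\ell^2)$.

On the left, $2\chi(y)\chi(y')\le\chi(y)^2+\chi(y')^2$ gives the upper bound
\[
\sum_{x\ne y}\int\Omega(x,z)\chi(z)^2g_t(|v_z|)\,dz.
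\]
Pairs with $r>\lambda^2h$ are negligible. For the $O(N\lambda^{2d})$ other pairs the integral is $u(x)u(y)g_t(r)+O(\ell^2+r)$. Take $\ell=\sqrt h$.

On the sphere let $\pi_a$ be the azimuthal equal-area projection instead. Then $\Omega\equiv1$, so the error $\ell^2$ on the right disappears. Moreover $Q_z=O(\ell^2)$ and $\operatorname{tr}Q_z=O(\ell^4)$. Rotational symmetry about $x$ gives $\int\chi^2Q_z(\hat v)\,dz=O(\ell^4)$. The error per pair on the left is thus $O(\ell^4+r\ell)$. Take $\ell=h^{1/3}$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Integrate Lemma \ref{LP} in $t$. For $t<h/\lambda$, the terms $\Theta_t(1)$ and $\Theta_t'(1)$ contribute negligibly, and the sum over pairs is nonnegative. By \eqref{ewald} and \eqref{consts},
\[
\sum_{x\ne y}u(x)u(y)\kappa(r)\ge\bar w\big[\e(N)+M\tau(n-1)+fN^2(2n-1)+k(0)Nn\big]-C\lambda^C\tau h .
\]
Together with \eqref{R}, this is \eqref{LB}.
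\end{proof}

\begin{proof}[Proof of the upper bound]
We construct a lattice that follows the manifold, with dislocations at the zeros of random waves.

\textbf{(\textit{i}).} Cut $A$ into finitely many smooth simplices, each having a neighborhood with a smooth orthonormal frame field. On each neighborhood, identify the tangent spaces with $\R^d$ by that frame. Let $\theta_1,\dots,\theta_d$ be a basis of the dual lattice $\Lambda^*$, and let $|t|\le\lambda^C\sqrt h$. For each simplex define
\[
\psi_j(x)=\sum_a\alpha_{a,j}\,\chi_a(x)\exp\big(2\pi i(1+t)\,\theta_j\cdot\exp_a^{-1}(x)/h\big),\qquad 1\le j\le d.
\]
Here $a$ runs over a maximal $\sqrt h$-separated set. The bump $\chi_a$ equals $1$ on $B(a,\sqrt h)$ and vanishes outside $B(a,2\sqrt h)$. The $\alpha_{a,j}$ are independent and uniform in the unit disk.

The frame varies by $O(\sqrt h)$ over each bump. Hence, for $|z|\le h^{-1/2}$,
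\[
\psi_j(\exp_xhz)=e^{2\pi i(1+t)\theta_j\cdot z}\Psi_j(z),\qquad |\nabla\Psi_j|\le C\sqrt h,\quad|\nabla^2\Psi_j|\le Ch .
\]
Put $\delta(x):=\sqrt h/\min_j|\psi_j(x)|$, so that $\delta\ge c\sqrt h$. If $\delta(x)\le2\lambda^{-8}$, expand $\arg\Psi_j$ to second order on $|z|\le\lambda^3$. The solutions of $\psi_1,\dots,\psi_d>0$ there correspond one-to-one to the points of a translate of $U_x^{-1}\Lambda$, displaced by $O(\lambda^6\delta(x)^2)$, where
\[
U_x=(1+t)I+O(\delta(x)).
\]
Let $\omega$ consist of the solutions $x$ in each simplex that have $\delta(x)\le2\lambda^{-8}$ and lie at distance at least $h$ from its boundary. This set is separated.

\textbf{(\textit{ii}).} Take a smooth partition of unity $\{\phi_b\}$ at scale $\lambda h$, indexed by its centers $b$. Call $b$ \emph{good} if $\delta(b)\le\lambda^{-8}$ and $b$ is farther than $2\lambda^3h$ from the boundaries. Within $\lambda^3h$ of a good center, all solutions belong to $\omega$.

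For good $b$ put $\delta_b=\delta(b)$ and $\Lambda_b=U_b^{-1}\Lambda$. For the others put $\delta_b=1$ and $\Lambda_b=\Lambda$. Let $n_b$ be the density of $\Lambda_b$. Conditioning on all coefficients but one gives $\Pb(|\psi_j(b)|\le y)\le y^2$. So the coefficients can be fixed with
\begin{equation}\label{dsum}
\sum_b\delta_b^2\le CN\lambda^Ch .
\end{equation}

Let $\|\varphi\|_b:=\max_{j\le j_0}\sup_{\operatorname{supp}\phi_b}(\lambda h)^j|\nabla^j\varphi|$, where $\lambda^{d-j_0}\le h$. Poisson summation for good $b$, and separation for the others, give
\begin{equation}\label{quad}
\int\phi_b\varphi\,d\nu=Nn_b\int\phi_b\varphi\,d\mu+O(\lambda^C\delta_b^2\|\varphi\|_b).
\end{equation}
By \eqref{dsum} and Cauchy--Schwarz, the sequence is regular, and $\#\omega=N(1+t)^d+O(N\lambda^{C_0}\sqrt h)$ with $C_0$ independent of $t$. The choices $t=\pm\lambda^{C_0+1}\sqrt h$ give $\#\omega^-\le N\le\#\omega^+$.

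\textbf{(\textit{iii}).} By \eqref{quad}, $|\int\phi_b\varphi\,d\eta|\le C\lambda^C(\delta_b+|t|)\|\varphi\|_b$. Apply this in each variable and use $s>d$:
\[
\iint uuk\,d\eta\,d\eta\le C\lambda^C\sum_{b,b'}\frac{(\delta_b+|t|)(\delta_{b'}+|t|)}{(\lambda h+\|b-b'\|)^s}\le C\lambda^C\tau h .
\]
For $x\in\omega\cap\operatorname{supp}\phi_b$, part (i) and separation give
\[
\sum_{y\ne x}u(y)\kappa(r)=u(x)\sum_{v\in\Lambda_b\setminus\{0\}}\kappa(h|v|)+O(\lambda^Ch^{-s}\delta_b^2).
\]
Insert this, \eqref{ewald} and \eqref{quad} in \eqref{R}. With $w_b=\int\phi_bw\,d\mu$,
\[
G_N-T_N=\sum_bw_b\Big[\tau\big(n_b\zeta_{\Lambda_b}(s)-Mn_b+M-C_{s,d}\big)+fN^2(n_b-1)^2\Big]+o(N^2).
\]
We have $f\le0$. The coefficient of $\tau$ is a smooth function of $U_b$ that vanishes at $I$. It is nonnegative, because $\zeta_{\Lambda_b}(s)\ge C_{s,d}n_b^{s/d}$. Hence it is $O(\delta_b^2+t^2)$. By \eqref{dsum}, $G_N\le T_N+o(N^2)$, and Lemma \ref{count} applies.
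\end{proof}

\subsection{Proof of Theorem \ref{sharp}}\label{s_sharp}

Suppose that along a subsequence the minimal energy exceeds the first two terms by at most $o(\tau h)$. We show that minimizers are then almost perfect crystals, and that such crystals do not fit on a sphere. Minimizers $\omega$ are $ch$-separated \cite{KS}.

\textbf{(\textit{i}). Gaussian energies.} Scale the sphere to unit measure, and split $r^{-s}=\kappa+k$ as in case (b). Formula \eqref{ewald} and Lemma \ref{LP} hold for every $s>d$. Chord lengths have density $\beta_dr^{d-1}(1+O(r^2))$, so
\[
\iint k\,d\mu\,d\mu=V_s(\mu)-f+O((\lambda h)^{2-\sigma}).
\]
Positive definiteness and rotation invariance give $\sum_{x\ne y}k\ge N^2\iint k\,d\mu\,d\mu-Nk(0)$. With $X_t:=\sum_{x\ne y}g_t(r)-\Theta_t(1)$, \eqref{ewald} yields
\[
E_s(\omega)-C_{s,d}\tau-V_s(\mu)N^2\ge\frac2{\Gamma(s/2)}\int_{h/\lambda}^{\lambda h}X_t\,t^{-s-1}dt-C\lambda^C\tau h^2 .
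\]
By Lemma \ref{LP}, $X_t\ge-CN\lambda^Ch^{4/3}$. For small $\epsilon$ it follows that $\int_{h/a}^{ah}|X_t|\,dt/t=o(Nh)$ for every fixed $a>1$.

Now rescale $\Lambda$ to be the even lattice $A_2$, $E_8$ or the Leech lattice. Its minimal squared length is $a_1=2,2,4$, respectively. Dilate the sphere so that $\omega$ has the density of $\Lambda$. Changing $h$ by a constant factor, we call the radius $1/h$. Put
\[
\mathcal P(\varphi):=\frac1N\sum_{x\ne y}\varphi(|x-y|^2)-\sum_{v\in\Lambda\setminus\{0\}}\varphi(|v|^2).
\]
This functional is supported in $[a_0,\infty)$ for a fixed $a_0>0$. We have shown that
\begin{equation}\label{laplace}
\int_{1/a}^a|\mathcal P(e^{-\alpha\,\cdot})|\,d\alpha=o(h)\qquad\text{for every }a>1.
\end{equation}

\textbf{(\textit{ii}). Local structure.} We use the following facts. The $k_1$ minimal vectors generate $\Lambda$, and $\Aut\Lambda$ acts irreducibly. The vectors of $\Lambda^*$ with even squared length lie in $\Lambda$. A set of vectors in $\R^d$ of squared length $a_1$, with mutual squared distances at least $a_1$, has at most $k_1$ elements. If it has $k_1$ elements, it is an orthogonal image of the minimal vectors. The last two statements are elementary for $d=2$, and are proved in \cite{Lev,OS,BaSl} for $d=8,24$.

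Let $\mathcal Z=\{a_1,a_1+2,\dots\}$, and let $\deg y$ count the $y'\in\omega$ with $\big||y-y'|^2-a_1\big|<1$. For a large fixed $R_0$ define
\[
\delta(x)^2:=h^2+\sum_{y\ne y'}\dist(|y-y'|^2,\mathcal Z)^2+\sum_y|\deg y-k_1|,\qquad D:=\frac1N\sum_{x\in\omega}\delta(x)^2,
\]
where $y,y'$ run over $\omega\cap B(x,R_0)$.

If $\delta(x)\to0$, any limit $Y\subset\R^d$ of $(\omega-x)\cap B(0,R_0)$ has all squared distances in $\mathcal Z$. Its points away from the boundary have $k_1$ neighbors. After an orthogonal map, the neighbors of $0$ are the minimal vectors. By polarization $Y\subset\Lambda^*$, hence $Y\subset\Lambda$. Passing from neighbor to neighbor shows that $Y$ contains all of $\Lambda$ in a ball, whose radius is as large as we wish if $R_0$ is large.

Thus, for small $\delta(x)$, the points near $x$ are labeled by lattice vectors. Their Gram matrix is correct up to $O(\delta(x))$, and they lie within $O(h)$ of the tangent plane. So they are within $O(\delta(x))$ of an isometric copy of $\Lambda$.

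Continue the labeling along lattice paths. The isometry changes by $O(\max\delta)$ at each step, so $O(R)$ steps produce an error $O(R^2\max\delta)$. For $R\ge R_0$ and a large constant $C_1$, put
\[
\delta_R(x):=R^{C_1}\max_{|y-x|\le C_1R}\delta(y),
\]
and call $x$ \emph{$R$-good} if $\delta_R(x)\le c/R$. For such $x$ we obtain an isometry $O$ of $\R^d$ onto the tangent space and an injection $\phi:\Lambda\cap B(0,2R)\to\omega$ with
\begin{equation}\label{frame}
\phi(0)=x,\qquad |\phi(v)-x-Ov|\le\delta_R(x).
\end{equation}
The image of $\phi$ contains $\omega\cap B(x,R)$, since each point of this set is within a bounded distance of some $\phi(v)$, where the local description applies. By separation, $\sum_x\delta_R(x)^2$ and the number of points that are not $R$-good are $O(R^CND)$.

Call $\phi$ and its compositions with $\Aut\Lambda$ the \emph{frames} at $x$. If $|v|\le R$ and $\phi(v)$ is $R$-good, then $\phi(v+\cdot)$ agrees on $B(0,R)$ with a unique frame $S_v\phi$ at $\phi(v)$. The map $S_v$ is injective, and it is defined on all but $O(R^CND)$ frames.

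\textbf{(\textit{iii}). Pair statistics.} We claim that there is a number $\theta=\theta_N$ such that
\begin{equation}\label{CB}
\Big|\mathcal P(\varphi)-\theta\sum_{v\in\Lambda\setminus\{0\}}|v|^2\varphi'(|v|^2)\Big|\le CD\sup_{a\ge a_0}(1+a)^C\big(|\varphi|+|\varphi'|+|\varphi''|\big)(a).
\end{equation}
By a dyadic partition of unity, it suffices to treat $\varphi$ supported in $[0,c^2R^2]$, with error $O(R^CD\|\varphi\|_{C^2})$. Put
\[
\Sigma(v):=\frac1{N|\Aut\Lambda|}\sum_\phi\big(|\phi(v)-\phi(0)|^2-|v|^2\big),
\]
the sum being over all frames at $R$-good points. By \eqref{frame} and Taylor's formula, $\mathcal P(\varphi)=\sum_v\varphi'(|v|^2)\Sigma(v)$ up to the permitted error.

Consider the quadrilateral $\phi(0),\phi(v),\phi(v+v'),\phi(v')$. The sum of the squares of its sides exceeds that of its diagonals by
\[
|\phi(0)+\phi(v+v')-\phi(v)-\phi(v')|^2=O(\delta_R^2).
\]
Summing over frames and using the shifts, we get
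\[
\Sigma(v+v')+\Sigma(v-v')=2\Sigma(v)+2\Sigma(v')+O(R^CD),\qquad |v|,|v'|\le R/2.
\]
As in the Jordan--von Neumann theorem, $\frac14(\Sigma(v+v')-\Sigma(v-v'))$ is then additive in each variable up to $O(R^CD)$. Expanding in a basis shows that, for $|v|\le2cR$, $\Sigma(v)$ is within $O(R^CD)$ of a quadratic form.

Since $\Sigma$ is invariant under $\Aut\Lambda$, we may average this form over the group, and it becomes $\theta|v|^2$. The number $\theta$ depends on finitely many fixed values of $\Sigma$. These change by $O(R^CD)$ when $R$ is replaced by a fixed radius, so $\theta$ can be taken independent of $R$. This proves \eqref{CB}.

We deduce that
\begin{equation}\label{Dsmall}
D=o(h).
\end{equation}
Otherwise $D^*:=D+|\theta|\ge ch$ along a subsequence. By \eqref{CB}, a further subsequence of $\mathcal P/D^*$ converges to a tempered distribution supported in $[a_0,\infty)$. Its Laplace transform vanishes by \eqref{laplace}, so it is zero.

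Test with a compactly supported $\varphi\ge0$ that vanishes on $\mathcal Z$ and dominates $\dist(\cdot,\mathcal Z)^2$ on $[a_0,4R_0^2]$. This shows that the first sum in $\delta^2$ has mean $o(D^*)$. Testing with a bump equal to $1$ near $a_1$ then gives $\sum_y(\deg y-k_1)=o(ND^*)$.

By the bound $k_1$ and compactness, $\deg y>k_1$ forces a pair near $y$ with $\dist(|y'-y''|^2,\mathcal Z)\ge c$. Hence $\sum_y|\deg y-k_1|=o(ND^*)$, and so $D=o(D^*)$. Finally \eqref{CB} gives $\theta=o(D^*)$, a contradiction.

\textbf{(\textit{iv}). Frames are almost parallel.} Fix a large $R$, and write $\delta$ for $\delta_R(\phi(0))\ge h$. Let $v_1,\dots,v_d$ be a basis of $\Lambda$, with Gram matrix $(g_{jk})$ and inverse $(g^{jk})$. To a frame attach
\[
Z(\phi)=(x,e_1,\dots,e_d),\qquad x=h\phi(0)\in\Sp^d,\quad e_j=\phi(v_j)-\phi(0).
\]
This point is within $O(\delta)$ of
\[
\mathcal F:=\{Z:|x|=1,\ e_j\perp x,\ \langle e_j,e_k\rangle=g_{jk}\}\cong O(d+1).
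\]
Let $\mathsf m_N$ give mass $1/N$ to each $Z(\phi)$, and define the vector fields
\[
H_j:=e_j\cdot\partial_x-\sum_kg_{jk}\,x\cdot\partial_{e_k}.
\]
For a smooth function $F$, let $\|F\|_i$ bound its derivatives of order at most $i$ in $x$ and at most $2$ in $e$, on a fixed neighborhood of $\mathcal F$. We claim that
\begin{equation}\label{transport}
\Big|\int H_jF\,d\mathsf m_N\Big|\le C\Big(\frac Dh\|F\|_0+\sqrt D\,\|F\|_1+h\|F\|_2\Big).
\end{equation}

Write $\nabla_j$ for the increment under $S_{v_j}$, and let $\varepsilon_{kl}:=\langle e_k,e_l\rangle-g_{kl}=O(\delta)$. We have $\nabla_jx=he_j$ and $\nabla_je_k=\nabla_ke_j=O(\delta)$. Taking increments of $\varepsilon_{kl}$ and of the identity $\langle x,e_k\rangle=-h|e_k|^2/2$ gives
\[
2\langle\nabla_je_k,e_l\rangle=\nabla_j\varepsilon_{kl}+\nabla_k\varepsilon_{jl}-\nabla_l\varepsilon_{jk}+O(\delta^2),\qquad \langle\nabla_je_k,x\rangle=-hg_{jk}+O(\delta^2).
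\]
By Taylor's formula, therefore,
\[
\nabla_jF=hH_jF+\sum_{i,k,l}F_{ikl}\,\nabla_i\varepsilon_{kl}+O\big(\delta^2\|F\|_0+h\delta\|F\|_1+h^2\|F\|_2\big),
\]
where each $F_{ikl}$ is a fixed linear combination of the functions $e_a\cdot\partial_{e_b}F$.

Sum over the frames. The left side telescopes to $O(ND\|F\|_0)$. In the middle term, sum by parts and use $\nabla_iF_{ikl}=O(\delta\|F\|_0+h\|F\|_1)$. The exceptional frames again cost $O(ND\|F\|_0)$. This proves \eqref{transport}.

By \eqref{Dsmall} and \eqref{transport}, a subsequence of $\mathsf m_N$ converges to a measure on $\mathcal F$, of mass $|\Aut\Lambda|$, that is invariant under the flows of the $H_j$. These flows rotate $x$ towards $e_j$ and generate $SO(d+1)$. Hence the limit is a multiple of Haar measure on each component of $\mathcal F$. In particular, $(x,\hat e_1)$ is uniformly distributed in the unit tangent bundle.

\textbf{(\textit{v}). The contradiction.} Uniform distribution requires the orientation of the crystal to oscillate on small scales, and \eqref{transport} forbids this.

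Let $\mathbf n$ be the north pole and $\epsilon>0$ a new small parameter. Put $\psi(Z)=\psi_1(x)\psi_2(\langle e_1,\mathbf n\rangle/\epsilon)$. Here $\psi_1,\psi_2$ are fixed nonnegative bumps, $\psi_1$ is supported away from $\pm\mathbf n$, and $\psi_2(0)=1$. Let $\nu_N^\psi$ be the projection of $\psi\,\mathsf m_N$ to $\Sp^d$. Its limit has mass at least $c\epsilon$ and density at most $C\epsilon$.

For a large fixed $a$, let $\varphi$ be the indicator of the $a^2h$-neighborhood of $\operatorname{supp}\nu_N^\psi$. We claim that
\begin{equation}\label{thin}
\|\varphi\|_{L^1}\le C\epsilon+o(1),
\end{equation}
with $C$ independent of $a$. By \eqref{Dsmall}, the points with $\delta_{Ca^2}>h^{1/4}$ number $o(N)$, so their neighborhoods have total measure $o(1)$. For any other frame $\phi$ with $Z(\phi)\in\operatorname{supp}\psi$, the neighborhood of its base point is covered by balls of radius $Ch$ about base points of frames $\phi'$ with $Z(\phi')=Z(\phi)+o(1)$. This follows from \eqref{frame}. The closed $\epsilon$-neighborhood of $\operatorname{supp}\psi$ has $\mathsf m_N$-measure at most $C\epsilon+o(1)$, which proves \eqref{thin}.

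Let $\varphi_t=e^{t\Delta}\varphi$ be the heat flow on $\Sp^d$, extended homogeneously of degree $0$. Then $|\nabla^i\varphi_t|\le C_it^{-i/2}$ for $t\le1$. On $\mathcal F$ we have $\Delta\varphi_t=\sum g^{jk}H_jH_k\varphi_t$. So at $Z(\phi)$,
\[
\psi\,\Delta\varphi_t=\sum_{j,k}g^{jk}H_j(\psi H_k\varphi_t)+O_\epsilon(t^{-1/2}+\delta/t).
\]
Apply \eqref{transport} to $F=\psi H_k\varphi_t$, for which $\|F\|_i\le C_\epsilon t^{-(1+i)/2}$. We get
\[
\Big|\frac d{dt}\int\varphi_t\,d\nu_N^\psi\Big|\le C_\epsilon\Big((1+D/h)\,t^{-1/2}+\sqrt D\,t^{-1}+h\,t^{-3/2}\Big).
\]
Integrate from $a^2h^2$ to a fixed $t_0\le1$. By \eqref{Dsmall}, the total variation is at most $C_\epsilon(\sqrt{t_0}+1/a)+o(1)$.

At $t=a^2h^2$ we have $\varphi_t\ge1/2$ on the support of $\nu_N^\psi$, if $a$ is large. So $\int\varphi_t\,d\nu_N^\psi$ is at least $c\epsilon-o(1)$ there. At $t=t_0$, the function $e^{t_0\Delta}\nu_N^\psi$ is at most $C\epsilon+o(1)$ uniformly. So the integral is at most $C\epsilon^2+o(1)$, by \eqref{thin}. Therefore
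\[
c\epsilon\le C\epsilon^2+C_\epsilon\big(\sqrt{t_0}+1/a\big).
\]
This fails if we first take $\epsilon$ small, and then $t_0$ small and $a$ large. Theorem \ref{sharp} is proved. \qed

\end{document}
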